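\documentclass[reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\sm}{\setminus}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}
\title{Algebraic and topological almost concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
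Freedman proved that a knot in $S^3$ with Alexander polynomial one is topologically slice. Starting from the recent theorem that the free group of rank two is not good, we show that the analogous statement fails in every closed oriented $3$--manifold $Y$ whose fundamental group is not virtually solvable. Let $K\subset Y$ be a null homotopic knot, or any knot if $Y$ is irreducible. We find infinitely many knots that cobound capped gropes of every height with $K$, whose groups map onto the group of $K$ with perfect kernel, and no two of which are topologically almost concordant. A count of essential double points separates them, and its behaviour characterises virtually solvable $3$--manifolds. We also construct a virtual knot that bounds capped gropes of every height and is not topologically virtually slice.
\end{abstract}

\maketitle

\section{Introduction}

Nagel, Orson, Park and Powell~\cite{NOPP} showed that smooth and topological concordance of knots in a $3$--manifold still differ after local knotting is factored out. The topological concordances in their examples come from Freedman's theorem on knots of Alexander polynomial one, which turns algebraic information into an embedded surface. This article concerns the next question: does the algebra determine the topological theory? We show that in most $3$--manifolds it does not.

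Throughout, $Y$ is a closed, connected, oriented $3$--manifold and $I=[0,1]$. Two knots in $Y$ are \emph{topologically almost concordant} if, after a local knot is tied in one of them, they cobound a locally flat annulus in $Y\times I$. They are \emph{$I$--equivalent} if they cobound a topologically embedded annulus, which may be wild. We compare these relations with two conditions on knots $K,K'\subset Y$.
\begin{enumerate}
\item[(P)] There is an epimorphism $\pi_1(Y\sm K')\to\pi_1(Y\sm K)$ with perfect kernel, which preserves the meridian and the peripheral subgroup.
\item[(G)] The knots $K$ and $K'$ cobound capped gropes of every height in $Y\times I$.
\end{enumerate}
When $K$ is the unknot in $S^3$, condition (P) says that $K'$ has Alexander polynomial one. Condition (G), made precise in Section~\ref{subsec:seed}, places $K'$ in every term of the grope filtration of Cochran, Orr and Teichner~\cite{COT}.

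The four-dimensional input to our proofs is the theorem of~\cite{Ope26} that the free group $F_2$ is not good; see Theorem~\ref{thm:input}. That theorem appears in a recent preprint, and we use its statement without reproving it. Theorems~\ref{thm:A}, \ref{thm:B}(2) and~\ref{thm:C} depend on it, through Proposition~\ref{prop:seed} only.

Call a knot \emph{elliptic} if it is null homotopic, or if its homotopy class is conjugate into the fundamental group of an irreducible connected summand of $Y$. Every knot in an irreducible $3$--manifold is elliptic.

\begin{theoremalph}\label{thm:A}
Suppose that $\pi_1(Y)$ is not virtually solvable, and let $K\subset Y$ be an elliptic knot. There are infinitely many knots $K'\subset Y$ satisfying \textup{(P)} and \textup{(G)} such that no two of them, and none of them and $K$, are topologically almost concordant or $I$--equivalent.
\end{theoremalph}

Take $K$ to be the unknot. Then Theorem~\ref{thm:A} says that the analogue of Freedman's theorem fails in $Y$, and that the intersection of the grope filtration contains infinitely many topological almost concordance classes. The hypothesis on $Y$ excludes only the manifolds modelled on $S^3$, $S^2\times\R$, $\R^3$, Nil and Sol. Some hypothesis on $K$ is needed, since a homotopy class with a dual sphere contains a single concordance class~\cite{Yil,DNPR}.

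We separate the knots using a distance $d(K,K')$, defined in Section~\ref{subsec:loops}, which counts the essentially different double point loops that a singular annulus from $K$ to $K'$ must have. It is a lower bound for the number of double points of any topologically immersed annulus, and it is unaffected by local knots. For this distance the hypothesis on $Y$ is sharp.

\begin{theoremalph}\label{thm:B}
\leavevmode
\begin{enumerate}
\item If $\pi_1(Y)$ is virtually solvable, then $d(K,K')=0$ whenever $K$ and $K'$ cobound a capped grope of height two.
\item If $\pi_1(Y)$ is not virtually solvable and $K$ is elliptic, then $d(K,-)$ is unbounded on the knots satisfying \textup{(P)} and \textup{(G)}.
\end{enumerate}
\end{theoremalph}

The first part follows quickly from the work of Freedman and Quinn~\cite{FQ}, and the second part is the substance of the article.

The failure persists when the ambient manifold may be chosen to suit the knot. Following Turaev~\cite{Tur}, a knot in a thickened closed oriented surface $\Sigma$ is \emph{topologically virtually slice} if there is a compact oriented $3$--manifold $M$ with $\partial M=\Sigma$ such that the knot, placed in a collar of $\partial M$, bounds a locally flat disc in $M\times I$.

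\begin{theoremalph}\label{thm:C}
There is a handlebody $H$ and a knot in a collar of $\partial H$ that bounds capped gropes of every height in $H\times I$, but is not topologically virtually slice.
\end{theoremalph}

\subsection*{Context for the results}

Smooth almost concordance was studied by Celoria~\cite{Cel}, and the topological relation by Friedl, Nagel, Orson and Powell~\cite{FNOP}. Infinitely many topological classes are known to exist in many homotopy classes~\cite{Sch,FNOP,Yil,Ste}. They are detected by linking numbers in covers, twisted torsion, or Milnor type invariants. Conditions (P) and (G) are chosen to defeat invariants of this kind.

The relation between good groups and slicing problems goes back to Casson and Freedman; see~\cite[Chapter 12]{FQ} and~\cite{FL}. It concerns slice discs whose complement has free fundamental group, so it does not directly give a link in $S^3$ that is not slice. It does give a knot that is not slice in a $4$--dimensional $1$--handlebody, and Proposition~\ref{prop:seed} is a version of this standard observation. Our contribution is Theorem~\ref{thm:transplant}, which does not depend on~\cite{Ope26}. It inserts any number of independent copies of such a knot into a given knot in a given closed manifold. The use of covering spaces together with the embedding argument of Boden and Nagel~\cite{BN} is taken from~\cite{NOPP}. Here it is applied to covers with nontrivial fundamental group, in which the homotopy class of $K$ can then be killed.

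The input from~\cite{Ope26} cannot be avoided. If $F_2$ were good then every finitely generated group would be good, and (G) would imply topological concordance by~\cite[Theorem 3.4]{CP}. So the conclusion of Theorem~\ref{thm:A}, for any one pair $(Y,K)$ satisfying its hypotheses, is equivalent to the statement that $F_2$ is not good.

We do not settle whether a knot in $S^3$ that bounds gropes of every height is topologically slice. Nor do we settle the corresponding question in the other virtually solvable manifolds. By Theorem~\ref{thm:B}(1), an obstruction there would have to be different from ours.

\section{Loop sets, capped gropes, and basic constructions}

Knots are smooth and parametrised by $S^1=\R/\Z$. When a knot in $M$ is said to bound something in $M\times I$, it is regarded as lying in $M\times\{1\}$.

\subsection{Loop sets}\label{subsec:loops}

Let $M$ be a connected $3$--manifold, not necessarily compact, with universal cover $\wt M$. A \emph{singular concordance} from $K_0$ to $K_1$ is a continuous map $f\colon S^1\times I\to M\times I$ such that, for $i=0,1$, we have $f^{-1}(M\times\{i\})=S^1\times\{i\}$ and $f$ restricts to $K_i$ on this circle. Choose a lift $\wt f\colon\R\times I\to\wt M\times I$. There is an element $x\in\pi_1(M)$ with $\wt f(u+1,v)=x\wt f(u,v)$.

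\begin{definition}
The \emph{loop set} of $f$ is
\[L(f):=\{g\in\pi_1(M)\mid g\cdot\im\wt f\cap\im\wt f\neq\emptyset\}.\]
Since $\wt f([0,1]\times I)$ is compact, $L(f)$ is a finite union of sets $\gen x\{g,g^{-1}\}\gen x$. Write $|f|$ for the number of these sets other than $\gen x$. For freely homotopic knots, $d(K_0,K_1)$ is the minimum of $|f|$ over all singular concordances from $K_0$ to $K_1$.
\end{definition}

Changing the lift conjugates both $x$ and $L(f)$, so $|f|$ is well defined. Equivalently, $L(f)$ consists of the classes of the loops $f(\gamma)f(\gamma')^{-1}$, where $\gamma$ and $\gamma'$ are paths from the basepoint of $S^1\times I$ whose endpoints have the same image. Two properties follow.
\begin{itemize}
\item If $x^n\in\Gamma\leq\pi_1(M)$, then $\wt f$ descends to a map $\R/n\Z\times I\to(\wt M/\Gamma)\times I$ with loop set $L(f)\cap\Gamma$.
\item If $e\colon M\to M'$ is an embedding, then the image of $f$ in $M'\times I$ has loop set $e_*L(f)$.
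\end{itemize}

The loop set of a proper map of a disc to a $4$--manifold is defined in the same way. We call the disc \emph{$\pi_1$--null} if its loop set is $\{1\}$. Embedded discs are $\pi_1$--null. By compactness, so is any sufficiently close approximation of a $\pi_1$--null disc.

\begin{lemma}\label{lem:loops}
\leavevmode
\begin{enumerate}
\item If $f$ is injective then $L(f)=\gen x$. If $f$ is injective apart from $m$ double points, then $|f|\leq m$.
\item If two singular concordances are stacked, with matching lifts, then the loop set of the result is the union of their loop sets.
\item Let $R\subset M$ be a connected codimension zero submanifold meeting $K_0$ in a single arc. Let $f$ be the trace of a homotopy that moves this arc within $R$, fixing its ends. Let $\wt R$ be a component of the preimage of $R$ that meets the chosen lift of $K_0$. Then $L(f)$ lies in the subgroup generated by $x$ and the stabiliser of $\wt R$.
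\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows from the description by paths. For the second, the two images meet only in their common level, where both are the same embedded knot. For the third, the projection of $\im\wt f$ to $\wt M$ lies in the component of the preimage of $K_0\cup R$ that contains $\wt R$. The stabiliser of this component is the stated subgroup.
\end{proof}

Taking $R$ to be a ball in the last statement deals with local knots, and we obtain the following.

\begin{corollary}\label{cor:d}
The function $d$ is a pseudometric on the knots in each free homotopy class. It vanishes on pairs that are topologically almost concordant or $I$--equivalent.
\end{corollary}

\subsection{A knot in a handlebody}\label{subsec:seed}

Capped gropes are smooth, framed and properly immersed, as in~\cite[Chapter 2]{FQ}. Thus the body is embedded and the interiors of the caps meet only caps. We identify a disc-like capped grope with its $4$--dimensional thickening. This is a $1$--handlebody with the attaching circle in its boundary.

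Two knots \emph{cobound a capped grope of height $h$} if they cobound a smoothly embedded annulus with finitely many holes in $Y\times I$, whose holes are filled by disjoint disc-like capped gropes of height $h$ that otherwise miss the annulus.

A group $\Gamma$ is \emph{good} if the following holds for every disc-like capped grope $G$ of height $1.5$ and every homomorphism $\pi_1(G)\to\Gamma$: the framed attaching circle bounds an immersed disc in $G$ whose double point loops map trivially to $\Gamma$ \cite[Definition 3.2]{PRT}.

\begin{theorem}[{\cite[Section 1.1]{Ope26}}]\label{thm:input}
The free group $F_2$ is not good.
\end{theorem}

\begin{proposition}\label{prop:seed}
There are a $3$--dimensional handlebody $H$ and a knot $B\subset\Int H$, with Seifert surface $S\subset\Int H$, that have the following properties.
\begin{enumerate}
\item The knot $B$ bounds no $\pi_1$--null disc in $H\times I$.
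\item The knot $B$ bounds capped gropes of every height in $H\times I$.
\item The map $\pi_1(S)\to\pi_1(H)$ is trivial, curves on distinct lifts of $S$ to $\wt H$ have linking number zero, and each lift has a Seifert matrix $V$ that is a block sum of copies of $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G_0$ be a capped grope of height $1.5$ witnessing Theorem~\ref{thm:input}. Suppose its attaching circle bounded a $\pi_1$--null disc in $G_0$. We may take this disc to be a smooth generic immersion. As $\pi_2(G_0)=0$, it is homotopic rel boundary to the correctly framed disc obtained by contracting the grope. So its framing is wrong by an even number, and local kinks correct it. This contradicts the choice of $G_0$.

By grope height raising~\cite[Section 2.7]{FQ}, a capped grope of height at least $1.5$ contains capped gropes of every height with the same attaching circle. Choose one of height two, $G\subset G_0$. Its attaching circle bounds capped gropes of every height in $G$, and bounds no $\pi_1$--null disc in $G$.

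Write the thickened bottom stage of $G$ as $S\times D^2$. The second stage surfaces are attached along $\alpha_i\times\{p\}$ and $\beta_i\times\{p'\}$, where $\alpha_i,\beta_i$ is a symplectic basis of curves and $p\neq p'$ lie in $\partial D^2$. Choose nearby points $q,q'\in\partial D^2$ away from $p$ and $p'$. Then $S\times\{q\}$ lies in $\partial G$, has push-off $S\times\{q'\}$, and has boundary isotopic to the attaching circle. All surface stages have trivial image in $\pi_1(G)$, so they lift to the universal cover $\wt G$.

Each basis curve on $S\times\{q\}$ or $S\times\{q'\}$ bounds a surface in $G$, made of its product with a chord of $D^2$ and a parallel copy of a second stage surface. Lifts of these surfaces compute linking numbers in $\partial\wt G$. The surfaces for a curve and its own push-off can be taken disjoint. The only intersections between surfaces for curves at $q$ and surfaces for curves at $q'$ occur over the points $\alpha_i\cap\beta_i$, when the chords cross. This happens for exactly one of the pairs $(\alpha_i\times q,\beta_i\times q')$ and $(\beta_i\times q,\alpha_i\times q')$. Such an intersection lies in a single lift of $S\times D^2$. After reordering and reorienting the basis, this gives the linking numbers in (3).

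Finally write $G=H\times I$. The surface $S\times\{q\}$ is a thickened graph, so it can be isotoped in $\partial G$ into $H\times\{1\}$. Linking numbers in $\wt H$ agree with those in $\partial\wt G$. Let $B$ be the boundary of the resulting surface.
\end{proof}

\subsection{Tying $B$ into a knot}

Let $B$ be any null homotopic knot in a handlebody $H$. Fix an arc in $H$ from $B$ to a point of $\partial H$. In the situation of Proposition~\ref{prop:seed} we take its interior to miss $S$. Given a knot $K\subset Y$, an embedding of $H$ in $Y\sm K$, and an arc outside $H$ from that point to $K$, form the band sum $K\#B$ along the union of the two arcs. We say that $K\#B$ is obtained by \emph{tying in $B$}. The embedding need not preserve orientation.

Let $H^+\cong H$ be a regular neighbourhood of $H$ together with the outer arc. It meets $K$ in a boundary parallel arc $\alpha$. The knot $K\#B$ is obtained by replacing $\alpha$ with an arc $\alpha'\subset H^+$, which is homotopic to $\alpha$ in $H^+$ rel endpoints.

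\begin{proposition}\label{prop:PG}
Let $B$ be as in Proposition~\ref{prop:seed}, and let $K'$ be obtained from $K$ by tying in $B$ finitely many times, using disjoint handlebodies $H^+$. Then \textup{(P)} and \textup{(G)} hold.
\end{proposition}

\begin{proof}
Cutting the bands gives a cobordism from $K'$ to the union of $K$ and the copies of $B$. Continue $K$ as a product, and fill each copy of $B$ by a capped grope in its own copy of $H\times I$. This proves (G).

A composite of epimorphisms with perfect kernel has perfect kernel, so for (P) we may assume that $B$ is tied in once. Let $E_0$ and $E$ be the exteriors of $\alpha$ and $\alpha'$ in $H^+$, and put $F=\pi_1(H)$. The arc $\alpha$ cobounds a disc $S_0$ with an arc of $\partial H^+$. The arc $\alpha'$ cobounds $S'=S_0\natural S$ with the same arc. Cutting along $S_0$ shows that $\pi_1(E_0)=F*\gen z$.

Let $E^c$ be $E$ cut along $S'$. Since $\pi_1(S')\to F$ is trivial, there is an epimorphism
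\[\psi\colon\pi_1(E)\to F*\gen z\]
that is induced by inclusion into $H^+$ on $\pi_1(E^c)$ and sends the stable letter to $z$. With coefficients in $\Lambda=\Z[F*\gen z]$ we have an exact sequence
\[H_1(S';\Lambda)\to H_1(E^c;\Lambda)\to H_1(E;\Lambda)\to H_0(S';\Lambda)\to H_0(E^c;\Lambda).\]
The last map is the cellular boundary map of the Bass--Serre tree of the HNN decomposition of $F*\gen z$, so it is injective. By Alexander duality in $\wt H$, linking numbers with the lifts of $S$ identify $H_1(E^c;\Z F)$ with the free module $H^1(S)\otimes\Z F$. By Proposition~\ref{prop:seed}(3), the first map then has matrix $zV-V^T$, which is invertible. Hence $H_1(E;\Lambda)=0$, which says that $\ker\psi$ is perfect.

Identify $\partial E$ with $\partial E_0$, by the identity on $\partial H^+$, so that $\partial S'$ corresponds to $\partial S_0$. On the boundary, $\psi$ agrees with the map induced by $\partial E_0\subset E_0$. By the Seifert--van Kampen theorem, $\psi$ extends to an epimorphism of knot groups preserving the meridian and the peripheral subgroup. Its kernel is normally generated by the image of $\ker\psi$, so it is perfect.
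\end{proof}

\subsection{Covering spaces}\label{subsec:covers}

Choose spheres that cut $Y$ into punctured closed irreducible manifolds. Their preimages cut any cover of $Y$ into \emph{pieces}. Each piece is a cover of a closed irreducible manifold with a locally finite family of open balls removed. By geometrisation, a simply connected piece is a punctured $S^3$ or $\R^3$. We need the following form of the embedding argument of~\cite{BN}.

\begin{lemma}\label{lem:branch}
Let $W$ be made by gluing finitely many punctured connected codimension zero submanifolds of $S^3$ along their puncture spheres, in the pattern of a tree. Let $\Sigma_0$ be an unglued puncture sphere. Then any diffeomorphism $\Sigma_0\to\partial D^3$ extends to an embedding $W\to D^3$.
\end{lemma}

\begin{proof}
Filling the unglued punctures gives a connected sum of submanifolds of $S^3$. This embeds in a connected sum of copies of $S^3$. The complement of the ball that fills $\Sigma_0$ is a ball containing $W$, and diffeomorphisms of $S^2$ extend over $D^3$.
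\end{proof}

\section{A covering space adapted to a knot}\label{sec:cover}

In this section $\pi=\pi_1(Y)$ is not virtually solvable and $K\subset Y$ is an elliptic knot. Take $K(0)$ as basepoint, and write $x=[K]\in\pi$. Let $\wt K\colon\R\to\wt Y$ be the lift at the basepoint, and let $C$ be the centraliser of $x$. We use the following facts about $3$--manifold groups.
\begin{enumerate}
\item[(F1)] The group $C$ is finitely generated, and $\gen x$ is an intersection of finite index subgroups of $\pi$.
\item[(F2)] Either $\pi$ is acylindrically hyperbolic with no nontrivial finite normal subgroup, or $Y$ is Seifert fibred over a hyperbolic orbifold.
\item[(F3)] If $Q$ is acylindrically hyperbolic with no nontrivial finite normal subgroup and $1\neq g\in Q$, then there is an element $y$ of infinite order with $\gen{g,y}=\gen g*\gen y$.
\item[(F4)] A cover of a closed irreducible $3$--manifold that has finitely generated fundamental group is the interior of a compact manifold.
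\end{enumerate}
For (F1) in an irreducible manifold, see~\cite[Section 2.5]{AFW} and~\cite{Ham,AFW}. The general case follows because the centraliser of a nontrivial element of a free factor lies in that factor, and the factor is a retract of the residually finite group $\pi$. Fact (F2) is~\cite[Theorem 2.8]{MO} together with the Seifert fibre space theorem. Fact (F3) is the main theorem of~\cite{AD}. Fact (F4) is a consequence of the tameness theorem~\cite{Ago,CG}; see~\cite{Can}.

\subsection{Changing the track of the basepoint}

Along a concordance, the basepoint may travel around any element of $C$. The next lemma lets us correct this at no cost.

\begin{lemma}\label{lem:track}
There is a finite index normal subgroup $\pi'\trianglelefteq\pi$ with the following property. For every $c\in C$ there is a singular concordance $f_c$ from $K$ to itself, with a lift running from $\wt K$ to $c\wt K$, such that $L(f_c)\cap\gen x\pi'=\gen x$.
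\end{lemma}

\begin{proof}
Let $c_1,\dots,c_m$ generate $C$. The maps $\wt K$ and $c_j\wt K$ are both $x$--equivariant and $\wt Y$ is simply connected, so they are equivariantly homotopic. Let $f_j$ be the trace in $Y\times I$ of such a homotopy.

The set $\bigcup_jL(f_j)\sm\gen x$ is a finite union of double cosets of $\gen x$. By (F1) there is a finite index normal subgroup $\pi'$ such that $\gen x\pi'$ misses all of them. For general $c$, stack $C$--translates of the lifts $\wt f_j$ and of their reverses. By Lemma~\ref{lem:loops}(2), the resulting loop set is a union of $C$--conjugates of the $L(f_j)$. Both $\gen x$ and $\gen x\pi'$ are invariant under conjugation by $C$, so the lemma follows.
\end{proof}

\subsection{A free subgroup}

\begin{lemma}\label{lem:subgroup}
There are an integer $n\geq1$ and a free subgroup $F=\gen{a,b}\leq\pi'$ of rank two such that, with $P=\gen{x,F}$ and $\Gamma=\gen{x^n,F}$, one of the following holds.
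\begin{enumerate}
\item[(i)] The element $x$ has order $n$, $P=\gen x*F$, and $\Gamma=F$.
\item[(ii)] The element $x$ has infinite order, $n=1$, and $P=\Gamma=\gen x*F$.
\item[(iii)] The manifold $Y$ is Seifert fibred over a hyperbolic orbifold, $x^n$ is a nontrivial power of the regular fibre and is central in $P$, $P/\gen{x^n}=\Z/n*F$, and $\Gamma=\gen{x^n}\times F$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first alternative of (F2) put $Q=\pi$. In the second put $Q=\pi/\gen h$, where $h$ is the regular fibre. This group acts faithfully, properly and cocompactly on the hyperbolic plane. So in both cases $Q$ satisfies the hypothesis of (F3).

Let $\bar x$ be the image of $x$ in $Q$. There is a free subgroup $\bar F\leq Q$ of rank two with $\gen{\bar x,\bar F}=\gen{\bar x}*\bar F$. If $\bar x=1$, any free subgroup of rank two will do. Otherwise take $y$ from (F3) and choose $\bar F$ inside the free product of the groups $y^i\gen{\bar x}y^{-i}$, $i\geq1$.

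Lift $\bar F$ to $\pi$. A finite index subgroup of the lift lies in $\pi'$ and, in the Seifert case, centralises $h$. Let $F$ be a free subgroup of rank two in it. If $Q=\pi$, or $x=1$, or $\bar x$ has infinite order, then (i) or (ii) holds.

In the remaining case let $n$ be the order of $\bar x$. Since $\pi$ is torsion free, $x^n$ is a nontrivial power of $h$, and it commutes with $x$ and $F$. The group $P/\gen{x^n}$ is a quotient of $\Z/n*F$, and the composite $\Z/n*F\to P/\gen{x^n}\to Q$ is injective. This gives (iii).
\end{proof}

In every case there are epimorphisms $P\to\Z/n*F\to F$, and the image of $\Gamma$ in the middle group is $F$. Write $\varphi\colon P\to F$ for the composite. It kills $x$ and is the identity on $F$.

\subsection{Embedding the cover}

Let $Y_\Gamma=\wt Y/\Gamma$. The lift $\wt K$ descends to a knot $k\subset Y_\Gamma$ that covers $K$ with degree $n$. Let $X$ be the orientable $4$--dimensional handlebody with one $0$--handle and two $1$--handles, labelled $a$ and $b$. Thus $\pi_1(\partial X)=\pi_1(X)=F$.

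\begin{proposition}\label{prop:embed}
There are a connected codimension zero submanifold $U\subset Y_\Gamma$, with $\pi_1(U)=\Gamma$ and $k\subset\Int U$, and an embedding $e\colon U\to\partial X$ inducing $\varphi|_\Gamma$, with the following properties.
\begin{enumerate}
\item Every compact subset of $Y_\Gamma$ lies in a connected submanifold $U'\supset U$, with $\pi_1(U')=\Gamma$, over which $e$ extends as an embedding.
\item Every finite graph in a covering space of $\partial X$ can be moved into the preimage of $e(\Int U)$ by an ambient isotopy that fixes the preimage of $e(k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every automorphism of $F$ is induced by a diffeomorphism of $X$. So it is enough to find an embedding in a connected sum of copies of $S^1\times S^2$ that induces the quotient of $\Gamma$ by the normal closure of $x^n$, and has properties (1) and (2).

In case (iii), $Y_\Gamma$ is an oriented circle bundle over the quotient of the hyperbolic plane by $F$. Thus $Y_\Gamma=\Int\Sigma\times S^1$, where $\Sigma$ is a compact oriented surface with boundary and the circle represents $x^n$. Take $U=Y_\Gamma$ and include it in $\partial(\Sigma\times D^2)$. Then (1) is immediate. The complement of the image is a union of solid tori, so (2) follows from general position.

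In cases (i) and (ii), $\Gamma$ is a finitely generated free group. It is the free product of the fundamental groups of the pieces of $Y_\Gamma$ and that of the dual graph. So there is a finite connected union $U$ of pieces, with $k\subset\Int U$, such that each complementary component is simply connected and is attached along one sphere. Let $Y^*$ be obtained from $U$ by filling all its boundary spheres with balls.

A filled piece has finitely generated free fundamental group and covers a spherical or aspherical manifold. By (F4) it is $S^3$ or the interior of a handlebody. Hence $Y^*$ is a finite connected sum of such manifolds and copies of $S^1\times S^2$.

Embed each of these handlebodies in its double, with one exception in case (ii). There, since $K$ is elliptic, some $\Gamma$--conjugate of $x$ lies in the fundamental group of one of the handlebodies, say $A$. This element is primitive in $\Gamma$, and hence in $\pi_1(A)$ by the Kurosh subgroup theorem. Every automorphism of $\pi_1(A)$ is induced by a diffeomorphism, so $A=(S^1\times D^2)\natural A'$, where the core of the solid torus represents this element. Embed $A$ as a Heegaard handlebody in the connected sum of $S^3$ and the double of $A'$, with the solid torus unknotted in $S^3$.

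The connected sum of these embeddings is an embedding of $Y^*$ inducing the required quotient. Let $e$ be its restriction to $U$.

For (1), take $U'$ to be a larger finite connected union of pieces. Lemma~\ref{lem:branch} embeds the closure of each component of $U'\sm U$ in the corresponding filling ball of $Y^*$. For (2), note that the complement of $Y^*$ in $\partial X$ is a finite union of handlebodies, and that $Y^*\sm\Int U$ is a locally finite union of balls in $Y^*$. All of these miss $k$. By general position, push the graph off the preimage of the handlebodies, and then off the preimage of the balls.
\end{proof}

\section{Algebraic versus topological in a closed $3$--manifold}

The goal of this section is the following statement, from which Theorems~\ref{thm:A} and~\ref{thm:B} will follow.

\begin{theorem}\label{thm:transplant}
Let $B$ be a null homotopic knot in a handlebody $H$ that bounds no $\pi_1$--null disc in $H\times I$. Suppose that $\pi_1(Y)$ is not virtually solvable, and let $K\subset Y$ be an elliptic knot. For each $N\geq1$ there is a knot $K_N$, obtained from $K$ by tying in $B$ along $N$ disjoint handlebodies, such that $d(K,K_N)\geq N$.
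\end{theorem}

We keep the notation of Section~\ref{sec:cover}, and write $r$ for the genus of $H$.

\subsection{Construction of the knots}

For an integer $\ell\geq 1$ and $1\leq s\leq N$, put
\[F^{(s)}:=\gen{\,b^iab^{-i}\mid \ell+(s-1)r\leq i<\ell+sr\,}\leq F.\]
These subgroups are free of rank $r$, and any two of them intersect trivially.

Let $X_s$ be the based cover of $X$ corresponding to $F^{(s)}$. It is a thickened graph. It has a compact core, made of $r$ $0$--handles joined in a row by $b$--handles, each carrying an $a$--loop. The rest of $X_s$ consists of thickened trees, attached to the core along finitely many $3$--balls. Let $T_s$ be the thickened tree containing the basepoint. The basepoint is at least $\ell$ edges from the core.

Since $\varphi(x^n)=1$, the knot $e(k)$ is null homotopic. So it lifts at the basepoint to a knot $\wh k\subset\partial X_s$. Fix $\ell$ so large that $\wh k$ lies in $T_s$, away from the core, for every $s$.

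Identify the core with $H\times I$ in such a way that the attaching balls of the trees lie in $H\times\{0\}$. Then $B\subset H\times\{1\}\subset\partial X_s$. Tie $B$ into $\wh k$ along an arc in $\partial X_s$ that ends near the basepoint of $\wh k$ and crosses the sphere separating $T_s\cap\partial X_s$ from the rest of $\partial X_s$ exactly once.

\begin{lemma}\label{lem:nodisc}
The knot $\wh k\#B$ bounds no $\pi_1$--null disc in $X_s$.
\end{lemma}

\begin{proof}
Such a disc would lie in the union $X'$ of the core and finitely many finite thickened trees. These trees are $4$--balls, so there is a diffeomorphism $X'\cong H\times I$ that is the identity on $H\times\{1\}$. In $\partial X'$ the knot $\wh k$ lies in a ball whose boundary is crossed once by the band. Thus $\wh k\#B$ is $B$ with a local knot tied in it. Untying the local knot by a homotopy in a ball gives a $\pi_1$--null disc for $B$, by Lemma~\ref{lem:loops}(3). This is a contradiction.
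\end{proof}

We now move these band sums down to $Y$. Let $\Theta_s\subset\partial X_s$ be a graph formed from a spine of $H\times\{1\}$ and the arc to $\wh k$. By Proposition~\ref{prop:embed}(2), after an ambient isotopy fixing $\wh k$ we may assume that $\Theta_s$ lies in the preimage $\wh U_s$ of $e(\Int U)$. There is a local diffeomorphism
\[p_s\colon\wh U_s\longrightarrow e(\Int U)\xrightarrow{\,e^{-1}\,}\Int U\longrightarrow Y,\]
which takes $\wh k$ to $K$.

After a further small isotopy, each $p_s$ embeds $\Theta_s$, the $N$ images are disjoint, and each image meets $K$ only at its endpoint. These endpoints lie in a short arc of $K$ next to the basepoint. Shrink the handlebody $H^+\subset\partial X_s$ to a thin regular neighbourhood of $\Theta_s$. Its images $H_s^+\subset Y$, for $1\leq s\leq N$, are then disjoint embedded handlebodies, each meeting $K$ in one arc. Define $K_N$ by tying in $B$ in each of them.

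Let $G_s\leq\pi$ be the image of $\pi_1(H_s^+)$, based using the short arc of $K$. By construction $G_s\leq\Gamma$, and $\varphi$ maps $G_s$ isomorphically onto $F^{(s)}$.

\subsection{Proof of Theorem~\ref{thm:transplant}}

Suppose that $f$ is a singular concordance from $K$ to $K_N$ with $|f|<N$. Lift $f$ so that its upper end is the lift of $K_N$ at the basepoint. This lift is $x$--equivariant, so its lower end is $c\wt K$ for some $c\in C$.

Each set $\gen x\{g,g^{-1}\}\gen x$ either misses $P$, or lies in $P$ and is sent by $\varphi$ to $\{\varphi(g)^{\pm1}\}$. The $N$ groups $F^{(s)}$ intersect trivially in pairs. Hence there is an $s$ such that
\begin{equation}\label{eq:clean}
\varphi\big(L(f)\cap P\big)\cap F^{(s)}=\{1\}.
\end{equation}
Fix this $s$, and let $J$ be the knot obtained from $K$ by tying in $B$ in $H_s^+$ only.

\begin{claim}
There is a singular concordance $f'$ from $K$ to $J$ that satisfies \eqref{eq:clean} and whose lift joins the lifts of $K$ and $J$ at the basepoint.
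\end{claim}

Below $f$, stack the singular concordance $f_c$ of Lemma~\ref{lem:track}. Since $P\leq\gen x\pi'$, its loop set meets $P$ only in $\gen x$. Above $f$, stack homotopies that remove $B$ from $H_t^+$, one for each $t\neq s$. By Lemma~\ref{lem:loops}(3), the loop set of such a homotopy lies in $\gen{x,G_t}$, which $\varphi$ sends to $F^{(t)}$. The claim now follows from Lemma~\ref{lem:loops}(2).

The handlebody $H_s^+$ lifts homeomorphically to $U\subset Y_\Gamma$, next to the basepoint. Write $k\#B$ for the result of tying $B$ into $k$ in this lift.

\begin{claim}
There is a singular concordance $f''$ from $k$ to $k\#B$ in $Y_\Gamma\times I$, whose lift joins the lifts at the basepoint, with $\varphi(L(f''))\cap F^{(s)}=\{1\}$.
\end{claim}

The lift of $f'$ descends to a singular concordance in $Y_\Gamma\times I$ with loop set $L(f')\cap\Gamma$. It runs from $k$ to an $n$--fold cover $k'$ of $J$. If $n=1$ then $k'=k\#B$ and we are done.

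In general, $k'$ passes $n$ times through the preimage of $H_s^+$. For $0\leq j<n$, the $j$th passage is through the component corresponding to the double coset $\Gamma x^jG_s$. These double cosets have different images in $\Z/n$, so each of the components meets $k'$ in one arc. For $j\neq0$ the component has fundamental group $\Gamma\cap x^jG_sx^{-j}$. This group is trivial, since it injects into $F\cap x^jFx^{-j}=\{1\}$ in $\Z/n*F$. By Lemma~\ref{lem:loops}(3), the copies of $B$ with $j\neq0$ can therefore be removed by homotopies with loop set $\gen{x^n}$. Stacking these on top proves the claim.

The projection of $f''$ to $Y_\Gamma$ is compact. By Proposition~\ref{prop:embed}(1), an extension of $e$ carries $f''$ to a singular concordance in $\partial X\times I$ with loop set $\varphi(L(f''))$. It is null homotopic, so it lifts to a singular concordance in $\partial X_s\times I$. Since the lift of $f''$ joins the lifts at the basepoint, this one runs from $\wh k$ to $\wh k\#B$. Its loop set is
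\[\varphi(L(f''))\cap F^{(s)}=\{1\}.\]

Attach $\partial X_s\times I$ to $X_s$ as an external collar, along $\partial X_s\times\{0\}$. The knot $\wh k$ bounds a proper singular disc in the simply connected manifold $T_s$. This disc meets the annulus only along $\wh k$. Their union is therefore a $\pi_1$--null disc bounded by $\wh k\#B$. This contradicts Lemma~\ref{lem:nodisc}, and proves Theorem~\ref{thm:transplant}.\qed

\subsection{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Virtually solvable groups are good~\cite{FQ,FT}, and a capped grope of height two contracts to one of height $1.5$. So in (1), each hole in the annulus can be filled by an immersed disc, inside its own capped grope, whose double point loops are trivial in $\pi_1(Y)$. The resulting singular concordance has $|f|=0$.

For (2), apply Theorem~\ref{thm:transplant} to the knot of Proposition~\ref{prop:seed}, which is null homotopic by part (3) of that proposition. The knots $K_N$ satisfy (P) and (G) by Proposition~\ref{prop:PG}.
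\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The integers $d(K,K_N)$ are positive and unbounded. Pass to a subsequence on which they are distinct, and apply Corollary~\ref{cor:d}.
\end{proof}

\section{Algebraic versus topological for virtual knots}

For Theorem~\ref{thm:C} we must rule out every filling of a surface at once. We add clasps to $B$ whose linking numbers determine the filling up to connected sum. The use of linking numbers in the universal cover as a slicing obstruction is classical; see~\cite{Sch}.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $H$, $B$ and $S$ be as in Proposition~\ref{prop:seed}. Put $\Sigma=\partial H$ and take a collar $\Sigma\times[0,2]\subset H$, with $\Sigma\times\{0\}=\partial H$. Shrink $H$ to a thin neighbourhood of a spine, and push this neighbourhood off the spine and into the collar. After this isotopy, $S$ lies in a copy $H'\subset\Sigma\times(0,1)$ of $H$. In particular $\pi_1(S)$ has trivial image in the fundamental group of the collar.

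Let $m_1,\dots,m_r\subset\Sigma\times\{3/2\}$ be a complete system of meridian curves of $H$. They bound disjoint discs in $H\sm(\Sigma\times[0,3/2))$. Thicken these discs to disjoint balls $D_i$ that miss $H'$. Let $W_i$ be the untwisted positive Whitehead double of $m_i$, formed in a thin solid torus in $D_i\cap(\Sigma\times(1,2))$.

Let $J\subset\Sigma\times(0,2)$ be the band sum of $B$ with $W_1,\dots,W_r$. We choose the $i$th band to cross $\partial D_i$ once, to miss the other balls, and to enter the solid torus by a short radial arc away from the clasp. Each $W_i$ is unknotted in $D_i$, so $J$ is isotopic to $B$ in $H$. Therefore $J$ bounds capped gropes of every height in $H\times I$, and bounds no embedded disc there.

Suppose that $J$ bounds a locally flat disc in $M\times I$, where $M$ is compact, connected and oriented, with $\partial M=\Sigma$.

\begin{claim}
Each $m_i$ is null homotopic in $M$.
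\end{claim}

The lifts of $J$ to $\wt M$ bound disjoint discs in $\wt M\times I$, so their pairwise linking numbers vanish. The same holds for the lifts of $B$, which bound the disjoint lifts of $S$. Changing one crossing in each clasp turns $J$ into a knot isotopic to $B$ in the collar. These crossing changes all have the same sign. Their double point loops are the classes $m_i^{\pm1}\in\pi_1(M)$, based using the bands. It follows that
\[0=\sum_{g\neq1}\lk(\wt J,g\wt J)\,g=\pm\sum_{i\,:\,m_i\neq1}(m_i+m_i^{-1})\in\Z[\pi_1(M)].\]
No terms on the right can cancel, and the claim follows.

By Dehn's lemma, the copies of the curves $m_i$ on $\partial M$ bound disjoint embedded discs in $M$. Thus $M\cong H\#M_0$ for a closed manifold $M_0$, by a diffeomorphism that is the identity on the collar.

Lift the slice disc to the cover of $M\times I$ corresponding to the free factor $\pi_1(H)$. The cover of $M$ consists of a once punctured copy of $H$, which contains $J$, and a simply connected manifold attached along the puncture sphere. The latter is a tree of punctured copies of $\wt H$, $\R^3$ and $S^3$, all of which embed in $S^3$. The projection of the lifted disc meets only finitely many of these. By Lemma~\ref{lem:branch}, a finite connected union containing them, attached at the puncture sphere, embeds in the ball that was removed from $H$. So $J$ bounds an embedded disc in $H\times I$, which is a contradiction.
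\end{proof}

\begin{thebibliography}{NOPP19}

\bibitem[AD19]{AD} C.~Abbott and F.~Dahmani, \emph{Property $P_{\mathrm{naive}}$ for acylindrically hyperbolic groups}, Math. Z. 291 (2019).

\bibitem[Ago04]{Ago} I.~Agol, \emph{Tameness of hyperbolic $3$--manifolds}, arXiv:math/0405568.

\bibitem[AFW15]{AFW} M.~Aschenbrenner, S.~Friedl and H.~Wilton, \emph{$3$--manifold groups}, European Mathematical Society, 2015.

\bibitem[BN17]{BN} H.~U.~Boden and M.~Nagel, \emph{Concordance group of virtual knots}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem[CG06]{CG} D.~Calegari and D.~Gabai, \emph{Shrinkwrapping and the taming of hyperbolic $3$--manifolds}, J. Amer. Math. Soc. 19 (2006).

\bibitem[Can08]{Can} R.~D.~Canary, \emph{Marden's tameness conjecture: history and applications}, in Geometry, analysis and topology of discrete groups, International Press, 2008.

\bibitem[Cel18]{Cel} D.~Celoria, \emph{On concordances in $3$--manifolds}, J. Topol. 11 (2018).

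\bibitem[CP16]{CP} J.~C.~Cha and M.~Powell, \emph{Casson towers and slice links}, Invent. Math. 205 (2016).

\bibitem[COT03]{COT} T.~D.~Cochran, K.~E.~Orr and P.~Teichner, \emph{Knot concordance, Whitney towers and $L^2$--signatures}, Ann. of Math. 157 (2003).

\bibitem[DNPR18]{DNPR} C.~W.~Davis, M.~Nagel, J.~Park and A.~Ray, \emph{Concordance of knots in $S^1\times S^2$}, J. Lond. Math. Soc. 98 (2018).

\bibitem[FL89]{FL} M.~H.~Freedman and X.-S.~Lin, \emph{On the $(A,B)$--slice problem}, Topology 28 (1989).

\bibitem[FQ90]{FQ} M.~H.~Freedman and F.~Quinn, \emph{Topology of $4$--manifolds}, Princeton University Press, 1990.

\bibitem[FT95]{FT} M.~H.~Freedman and P.~Teichner, \emph{$4$--manifold topology I: subexponential groups}, Invent. Math. 122 (1995).

\bibitem[FNOP19]{FNOP} S.~Friedl, M.~Nagel, P.~Orson and M.~Powell, \emph{Satellites and concordance of knots in $3$--manifolds}, Trans. Amer. Math. Soc. 371 (2019).

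\bibitem[Ham01]{Ham} E.~Hamilton, \emph{Abelian subgroup separability of Haken $3$--manifolds and closed hyperbolic $n$--orbifolds}, Proc. London Math. Soc. 83 (2001).

\bibitem[MO15]{MO} A.~Minasyan and D.~Osin, \emph{Acylindrical hyperbolicity of groups acting on trees}, Math. Ann. 362 (2015).

\bibitem[NOPP19]{NOPP} M.~Nagel, P.~Orson, J.~Park and M.~Powell, \emph{Smooth and topological almost concordance}, Int. Math. Res. Not. (2019).

\bibitem[Ope26]{Ope26} OpenAI, \emph{A boundary-only obstruction to four-dimensional disk embedding}, preprint, 24 September 2026, \texttt{github.com/openai/math}.

\bibitem[PRT25]{PRT} M.~Powell, A.~Ray and P.~Teichner, \emph{The $4$--dimensional disc embedding theorem and dual spheres}, Selecta Math. (2025).

\bibitem[Sch03]{Sch} R.~Schneiderman, \emph{Algebraic linking numbers of knots in $3$--manifolds}, Algebr. Geom. Topol. 3 (2003).

\bibitem[Ste25]{Ste} R.~Stees, \emph{Almost-concordance of knots in aspherical $3$--manifolds}, preprint, 2025.

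\bibitem[Tur08]{Tur} V.~Turaev, \emph{Cobordism of knots on surfaces}, J. Topol. 1 (2008).

\bibitem[Yil18]{Yil} E.~Z.~Yildiz, \emph{A note on knot concordance}, Algebr. Geom. Topol. 18 (2018).

\end{thebibliography}

\end{document}
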